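\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{scholium}[theorem]{Scholium}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand\e{\varepsilon}
\newcommand\bE{{\mathbb E}}
\newcommand\bP{{\mathbb P}}
\newcommand\bR{{\mathbb R}}
\newcommand\bX{{\mathbb X}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\cA{\mathcal{A}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cS{\mathcal{S}}
\newcommand\1{{\bf 1}}
\newcommand\qv[1]{\langle #1\rangle}

\title[Partitions preserving quadratic variation]{The partitions which preserve
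Brownian quadratic variation and local time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the sequences of deterministic partitions along which the quadratic
variation of Brownian motion converges almost surely. The necessary and sufficient
condition is that an entropy integral, computed in the Hausdorff distance between
partitions, tends to zero. It contains the classical sufficient conditions of L\'evy
and of Dudley. The same condition characterises the almost sure existence of the
pathwise local time and the almost sure convergence of the polygonal approximations to
L\'evy's area. Its sufficiency extends to all continuous semimartingales with Lipschitz
bracket. Finally, we identify the laws of random partitions which cannot distort the
quadratic variation, however the partitions are made to depend on the path.
\end{abstract}
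\maketitle

\section{Introduction}

F\"ollmer \cite{Fo81} showed that It\^o's formula is a statement about a single
continuous function $x$. It holds for every $f\in C^2$ once the sums
\begin{equation}\label{QV}
\qv{x}^{\pi_n}_t:=\sum_{t_j\in\pi_n}(x_{t_{j+1}\wedge t}-x_{t_j\wedge t})^2
\end{equation}
converge to a continuous limit along a sequence of partitions $(\pi_n)_n$ with
vanishing mesh. Davis, Ob\l\'oj and Siorpaes \cite{DOS} added local times and the
Tanaka--Meyer formula to this calculus. They also showed how much rests on the choice of
the sequence: along suitable random partitions, the quadratic variation of a Brownian
motion $W$ is any prescribed increasing process.

Which sequences, then, may be used? The question is much older than pathwise calculus,
and it is already hard for Brownian motion and deterministic partitions. The sums
$\qv{W}^{\pi_n}_1$ converge in probability whenever the mesh $|\pi_n|$ tends to zero. A
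pathwise theory needs almost sure convergence, which in general holds only along a
subsequence.

There are two classical sufficient conditions. L\'evy \cite{Le40} proved almost sure
convergence for refining partitions, at any speed. Dudley \cite{Du73} proved it when
$|\pi_n|\log n\to0$, with no relation between the partitions. Fernandez de la Vega
\cite{FV74} showed that $|\pi_n|=O(1/\log n)$ is not enough; see also Wr\'obel
\cite{Wr82}. The work closest to ours is that of Levental and Erickson \cite{LE03}, who
used decoupling to turn the question into one about Gaussian sequences. They obtained
further sufficient and necessary conditions and a new proof of L\'evy's theorem. More
recently, Cont and Das \cite{CD23} and Cont \cite{Co26} introduced roughness properties
of a path which make its variation invariant within certain classes of partitions. To
our knowledge, no geometric condition on a general sequence of partitions was known to
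be both necessary and sufficient.

Our main result, Theorem \ref{Main}, gives such a condition. Regard a partition as a
compact subset of $[0,1]$, and let $B(\pi,\e)$ be the ball around it in the Hausdorff
distance. Then $\qv{W}^{\pi_n}_1$ converges a.s.\ if and only if, for some probability
$\mu$ on compact sets,
\begin{equation}\label{Crit}
\int_0^{|\pi_n|}\log\frac{e}{\mu(B(\pi_n,\e))}\,d\e\longrightarrow0 .
\end{equation}
The theorems of L\'evy and Dudley follow from two simple choices of $\mu$. Behind the
criterion is a two-sided estimate, valid for every family of partitions (Theorem
\ref{TwoSided}).

Condition \eqref{Crit} governs more than the quadratic variation. It is equivalent to
the almost sure existence of the pathwise local time of \cite{DOS}, although for a
general path local time is a strictly stronger requirement \cite[Example 3.6]{DOS}. It
is also equivalent to the almost sure convergence of the areas of the polygons inscribed
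in a planar Brownian path, and hence to Wong--Zakai convergence in the rough path
topology. Its sufficiency holds for every continuous semimartingale with Lipschitz
bracket, with a null set which depends on the sequence only through $\mu$. The
partitions may therefore be chosen after the path has been seen. This leads to Theorem
\ref{Random}, which tells exactly which laws of random partitions can produce a
distortion of the kind found in \cite{DOS}. We do not attempt to characterise partitions
made of stopping times, which may be harmless for a different reason; for Lebesgue
partitions see Chacon, Le Jan, Perkins and Taylor \cite{CLPT}.

The sums \eqref{QV} form a Gaussian chaos of order two, and the usual chaining bound for
the supremum of a chaos cannot in general be reversed (see \cite{Ta14}). To prove
necessity we decouple, as in \cite{LE03}, and then project the chaos onto independent
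products of Gaussian variables, indexed by pairs of neighbouring Haar-type functions.
These coordinates detect the Hausdorff distance, so that Talagrand's theorem on
exponential processes \cite{Ta94} applies. To prove sufficiency we use a majorizing
measure in the manner of Fernique and Talagrand, treating separately the intervals of
each length.

The paper is organised as follows. Section \ref{sec-not} fixes the notation and defines
the entropy of a partition. Section \ref{sec-main} states the criterion and gives
examples. Sufficiency is proved in Section \ref{sec-suff} and necessity in Section
\ref{sec-nec}. Section \ref{sec-dep} deals with random partitions. A standard moment
bound is proved in the appendix.

\section{Pathwise calculus and the entropy of a partition}\label{sec-not}

We work on the time interval $[0,1]$. A \emph{partition} is a finite set
$\pi=\{0=t_0<\dots<t_N=1\}$. It is a point of the space $\cK$ of compact subsets of
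$[0,1]$ containing $0$ and $1$, which is compact for the Hausdorff distance $d_H$. Balls
$B(\pi,\e)\subseteq\cK$ are closed. The \emph{gaps} of $K\in\cK$ are the components of
$[0,1]\setminus K$. We denote their set by $\cG(K)$, so that
$|\pi|=\max_{I\in\cG(\pi)}|I|$. The endpoints of the gap containing a given time are
Borel functions of $K$, which gives the measurability of the functions of $K$ used below.
We write $x_I=x_{s,t}=x_t-x_s$ for $I=(s,t)$.

Let $\Pi=(\pi_n)_n$ have vanishing mesh and let $x$ be continuous. As in \cite{DOS},
$x\in\cQ^\Pi$ means that \eqref{QV} converges for all $t$ to a continuous function
$\qv{x}_t$. The discrete local time is
\[
L^\pi_t(u):=2\sum_{t_j\in\pi}|x_{t_{j+1}\wedge t}-u|\,
\1\{u\text{ lies between }x_{t_j\wedge t}\text{ and }x_{t_{j+1}\wedge t}\}.
\]
Each term of $L^\pi_t$ has integral equal to the corresponding term of $\qv{x}^\pi_t$.
For $p\in[1,\infty)$ we write $x\in\cL^\Pi_p$ if $L^{\pi_n}_t$ converges weakly in
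$L^p(du)$, for all $t$, to a limit $L_t$ which is weakly continuous in $t$. By
\cite[Theorem 3.1]{DOS}, $x\in\cL_1^\Pi$ if and only if $x\in\cQ^\Pi$ and
$(L^{\pi_n}_1)_n$ is equi-integrable. In that case $L_t$ is the occupation density of
$x$ relative to $d\qv{x}$, and for all $f\in W^{2,\infty}$
\[
f(x_t)-f(x_0)=\int_0^tf'(x_s)\,dx_s+\frac12\int_\bR L_t(u)f''(u)\,du ,
\]
the first integral being the uniform limit of Riemann sums along $\Pi$.

Filtrations satisfy the usual conditions, and $W$ is a standard Brownian motion. We
denote by $\cS$ the class of continuous $\bR^d$-valued semimartingales whose bracket
$[X]$ has a.s.\ Lipschitz paths. It contains every It\^o process whose volatility has
bounded paths. The letters $C,c$ stand for positive constants which depend at most on
$d$ and on their subscripts.

\begin{definition}
Let $\mu$ be a probability on $\cK$. The \emph{entropy of $\pi$ relative to $\mu$}, and
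the \emph{entropy of a nonempty family $F$} of partitions, are
\[
H_\mu(\pi):=\int_0^{|\pi|}\log\frac{e}{\mu(B(\pi,\e))}\,d\e,
\qquad \gamma(F):=\inf_\mu\,\sup_{\pi\in F}H_\mu(\pi).
\]
\end{definition}

Up to a constant, the integrand is the length of a description of $\pi$ to precision
$\e$ in the code defined by $\mu$. Notice that $H_\mu(\pi)\ge|\pi|$ and that
\begin{equation}\label{Mix}
H_\mu(\pi)\le H_{\mu'}(\pi)+|\pi|\log(1/w)\qquad\text{if }\mu\ge w\mu' .
\end{equation}
The whole space $\cK$ is covered by about $e^{c/\e}$ balls of radius $\e$, and
$\int_0d\e/\e$ barely diverges. A family of small entropy is thus only required to be
slightly less complex than the family of all partitions.

For a fixed number of points, \eqref{QV} is continuous in the points. Suprema over a
family of partitions can therefore be taken over a countable subfamily. We will pass
from convergence in probability to convergence in mean as follows.

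\begin{scholium}\label{Chaos}
There is $c_*>0$ with the following property. If $S$ is the supremum of the absolute
values of countably many elements of the second Wiener chaos and $\bP(S>\eta)<c_*$, then
$\bE S\le2\eta$.
\end{scholium}
\begin{proof}
By monotone convergence we may assume that the family is finite. The moments of a vector
valued chaos are equivalent \cite[Section 3.2]{LT91}, so $\|S\|_2\le C\|S\|_1$. If
$\bE S>0$, the Paley--Zygmund inequality gives $\bP(S>\bE S/2)\ge1/(4C^2)=:c_*$.
\end{proof}

\section{Almost sure convergence along a sequence of partitions}\label{sec-main}

\begin{theorem}\label{Main}
Let $\Pi=(\pi_n)_n$ be deterministic partitions with $|\pi_n|\to0$. The following are
equivalent.
\begin{enumerate}
\item\label{iQV} $\qv{W}^{\pi_n}_1$ converges a.s.
\item\label{iEnt} There is a probability $\mu$ on $\cK$ such that $H_\mu(\pi_n)\to0$.
\item\label{iSem} For every real valued $X\in\cS$, a.e.\ path belongs to $\cQ^\Pi$ and
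$\qv{X}=[X]$.
\item\label{iLT} A.e.\ path of $W$ belongs to $\cL_1^\Pi$.
\item\label{iArea} For a planar Brownian motion $(W,W')$, the polygonal areas
\[
\frac12\sum_{t_j\in\pi_n}\big(W_{t_j}W'_{t_{j+1}}-W'_{t_j}W_{t_{j+1}}\big)
\]
converge a.s.
\end{enumerate}
\end{theorem}

When these conditions fail, $\qv{W}^{\pi_n}_1$ diverges a.s. Indeed, adding a Lipschitz
function to $W$ changes $(\qv{W}^{\pi_n}_1)^{1/2}$ by $o(1)$, so convergence is a tail
event for the Schauder coefficients of $W$. Example \ref{NoLp} shows that $\cL_1$ cannot
be replaced by $\cL_p$ in item \ref{iLT} for any $p>1$.

The equivalence of the first two items comes from the next estimate. We make no claim
that the exponent $1/5$ is optimal.

\begin{theorem}\label{TwoSided}
For every nonempty family $F$ of partitions,
\[
c\,\gamma(F)\le\bE\sup_{\pi\in F}\big|\qv{W}^\pi_1-1\big|
\le C\big(\gamma(F)+\gamma(F)^{1/5}\big).
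\]
\end{theorem}

In particular $\bE\sup_{F}\qv{W}^\pi_1$ is comparable to $1+\gamma(F)$. By Scholium
\ref{Chaos}, the supremum is a.s.\ finite exactly when $\gamma(F)<\infty$.

Both theorems are proved in Section \ref{sec-nec}. We first show how the criterion is
checked. Let $N(F,\e)$ be the least number of balls of radius $\e$ which cover $F$.

\begin{corollary}\label{Cases}
A sequence $(\pi_n)_n$ with vanishing mesh satisfies the conditions of Theorem
\ref{Main} in each of the following cases.
\begin{enumerate}
\item[(a)] $|\pi_n|\log n\to0$ (Dudley's condition).
\item[(b)] The $\pi_n$ belong to a family $F$ with $\int_0^1\log N(F,\e)\,d\e<\infty$.
This holds if the sequence is refining (L\'evy's condition).
\item[(c)] $\pi_n=\pi_n'\cup\pi_n''$, where $(\pi_n')_n$ and $(\pi_n'')_n$ satisfy these
conditions.
\item[(d)] $\pi_n=\{\varphi(j/n)\}_{j=0}^n$, where $\varphi$ is an increasing
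homeomorphism of $[0,1]$ of class $C^{1+\alpha}$ for some $\alpha>0$. A single $\mu$
serves for all such $\varphi$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (a), give $\pi_n$ mass proportional to $n^{-2}$.

For (b), let $\mu=\sum_{k\ge1}2^{-k}\mu_k$, where $\mu_k$ is uniform on the centres of a
minimal cover of $F$ by balls of radius $2^{-k}$. For $2^{-k}\le\e<2^{-k+1}$ and
$\pi\in F$, the integrand of $H_\mu(\pi)$ is at most $1+k+\log N(F,2^{-k})$. This is an
integrable function of $\e$ which does not depend on $\pi$. Along a refining sequence
the set of dyadic intervals of order $k$ met by $\pi_n$ increases with $n$, so
$N(F,2^{-k})\le2^k+1$.

For (c), let $\mu$ be the image of $\mu'\otimes\mu''$ under
$(K',K'')\mapsto K'\cup K''$. Then
$H_\mu(\pi_n)\le H_{\mu'}(\pi_n')+H_{\mu''}(\pi_n'')$.

For (d), let $F_m$ consist of the partitions obtained from all $n$ and all $\varphi$
whose norm in $C^{1+1/m}$ is at most $m$. Those with $n\ge m/\e$ lie in $B([0,1],\e)$.
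The entropy bound for H\"older balls \cite{KT59}, applied for each remaining $n$, gives
$\log N(F_m,\e)\le C_m\e^{-m/(m+1)}$. Now mix over $m$ the measures given by (b), and
use \eqref{Mix}.
\end{proof}

The criterion also yields divergence, as in \cite{FV74}.

\begin{example}
There is a sequence with $|\pi_n|=O(1/\log n)$ along which $\qv{W}^{\pi_n}_1$ diverges
a.s.
\end{example}
For $m=1,2,\dots$ list the $2^m$ partitions which consist of the points $j/m$ and of any
subset of the $m$ midpoints. Their balls of radius $1/(5m)$ are disjoint. Whatever $\mu$
is, one of these balls has mass at most $2^{-m}$, and its centre has entropy at least
$(\log2)/5$.

\section{Sufficiency of the entropy condition}\label{sec-suff}

In the next theorem the partitions are allowed to depend on $\omega$ in any way.

\begin{theorem}\label{Suff}
Let $X\in\cS$ and let $\mu$ be a probability on $\cK$. Outside a single null set, the
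following hold for every sequence $\Pi=(\pi_n)_n$ such that $H_\mu(\pi_n)\to0$.
\begin{enumerate}
\item\label{sRS} Uniformly in $t\in[0,1]$,
\[
\sum_{t_j\in\pi_n}X_{t_j}\otimes X_{t_j\wedge t,t_{j+1}\wedge t}\to\int_0^tX\otimes dX,
\qquad
\sum_{t_j\in\pi_n}X_{t_j\wedge t,t_{j+1}\wedge t}^{\otimes2}\to[X]_t .
\]
\item\label{sLT} If $d=1$, the path belongs to $\cL_1^\Pi$, and its pathwise local time
is the semimartingale local time of $X$.
\end{enumerate}
\end{theorem}

Let $\bX_{s,t}:=\int_s^tX_{s,u}\otimes dX_u$, in its jointly continuous version. It
satisfies
\begin{equation}\label{Chen}
\bX_{s,t}=\bX_{s,u}+\bX_{u,t}+X_{s,u}\otimes X_{u,t},\qquad s\le u\le t.
\end{equation}
The error in the Riemann sum of item \ref{sRS} is
$E^\pi_t:=\sum_j\bX_{t_j\wedge t,t_{j+1}\wedge t}$. By It\^o's formula, the error in the
bracket is $E^\pi_t+(E^\pi_t)^{\top}$. The norm of a matrix is its largest entry in
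absolute value. For an interval $J\subseteq[0,1]$ we set
\[
v_J:=\sup_{s<t\in J}\big(|X_{s,t}|^2+|\bX_{s,t}|\big),\qquad
\zeta(J):=\sup_{s<t\in J}\frac{|X_{s,t}|^2+|\bX_{s,t}|}{|J|^{1/3}(t-s)^{2/3}},
\]
so that $v_J\le|J|\zeta(J)$. The following lemma is proved in the appendix.

\begin{lemma}\label{ExpMom}
Let $X$ be a continuous local martingale such that $\operatorname{tr}[X]$ is
$1$-Lipschitz. There is $c_0=c_0(d)>0$ such that
$\bE[e^{c_0\zeta(J)}\mid\cF_a]\le2$ for every deterministic interval $J$ with left
endpoint $a$.
\end{lemma}

We shall compare partitions one scale at a time. For $k\ge0$ let $\cG_k(K)$ be the set
of gaps of $K$ with length in $[2^{-k-2},2^{-k+2}]$. Fix an integer $r\ge5$. Two
intervals are \emph{partners} if their corresponding endpoints differ by at most
$2^{-k-r}$. Two elements of $\cK$ are \emph{$(k,r)$-close} if each gap in $\cG_k$ of
either one has a partner among the gaps of the other. Since these gaps have length at
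least $8\cdot2^{-k-r}$, the partner is unique, and distinct gaps have distinct partners.
Let $U^r_k(\pi)$ be the set of those $K$ which are $(k,r)$-close to $\pi$, and put
\[
H^r_\mu(\pi):=\sum_{k\ge0:\ 2^{-k-1}<|\pi|}2^{-k}\log\frac1{\mu(U^r_k(\pi))}.
\]
Suppose that $d_H(\pi,K)\le\delta$ and that $(s,t)$ is a gap of one of these sets, with
$t-s>2\delta$. The other set misses $(s+\delta,t-\delta)$ and has points within $\delta$
of both $s$ and $t$. Hence $B(\pi,2^{-k-r})\subseteq U_k^r(\pi)$, and comparing the sum
with an integral gives
\begin{equation}\label{HrH}
H^r_\mu(\pi)\le2^{r+1}H_\mu(\pi).
\end{equation}

\begin{proposition}\label{Key}
Let $X$ be as in Lemma \ref{ExpMom}, let $\mu$ be a probability on $\cK$, and fix
$r\ge5$ and $\lambda\ge0$. There is a random increasing function $R\ge0$ on $(0,1]$, with
$\bE R(\delta)\le C\delta$, such that a.s., for all partitions $\pi$,
\begin{align}
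|E^\pi_1|&\le C2^{-r/3}+C2^{r/3}\big(H^r_\mu(\pi)+R(|\pi|)\big),\label{Key1}\\
\sum_{I\in\cG(\pi)}v_I\1_{\{v_I>\lambda|I|\}}
&\le Ce^{-c\lambda}+C\big(H^r_\mu(\pi)+R(|\pi|)\big).\label{Key2}
\end{align}
\end{proposition}

\begin{proof}
\emph{Step 1.} We first consider one scale $k$ and one deterministic $K\in\cK$. Let
$\chi_k(x):=(1-|k+\log_2x|)^+$. This function vanishes outside $(2^{-k-1},2^{-k+1})$ and
is $3\cdot2^k$-Lipschitz, and $\sum_{k\ge0}\chi_k=1$ on $(0,1]$. For $J\in\cG_k(K)$ let
$J^*$ be the closed $2^{-k-3}$-neighbourhood of $J$ in $[0,1]$. Define
$N_k(K):=\#\cG_k(K)$ and
\[
S_k(K):=\sum_{J\in\cG_k(K)}\chi_k(|J|)\bX_J,\qquad
T^a_k(K):=\sum_{J\in\cG_k(K)}\zeta(J^*)\1_{\{\zeta(J^*)>a\}}.
\]
Each entry of $2^k\chi_k(|J|)\bX_J$ is centred given the past at the left endpoint of
$J$, and is bounded by $2\zeta(J)$. Lemma \ref{ExpMom} and successive conditioning give
constants $\theta_0\in(0,1]$ and $C_1$ such that
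\begin{equation}\label{ExpS}
\bE\exp\big(\theta2^k|S_k(K)|-C_1\theta^2N_k(K)\big)\le2d^2,\qquad0<\theta\le\theta_0 .
\end{equation}
Split $\cG_k(K)$ into two classes by taking every second gap. Within a class the
intervals $J^*$ do not overlap, and Lemma \ref{ExpMom} bounds the conditional mean of
$\exp(\frac{c_0}2\zeta(J^*)\1_{\{\zeta(J^*)>a\}})$ by $1+2e^{-c_0a/2}$. Successive
conditioning in each class and the Cauchy--Schwarz inequality give
\begin{equation}\label{ExpT}
\bE\exp\big(\tfrac{c_0}4T^a_k(K)-e^{-c_0a/2}N_k(K)\big)\le1,\qquad a\ge0 .
\end{equation}

\emph{Step 2.} We now choose, for each $\pi$ and $k$, a set close to $\pi$ at which
these variables are small. Take $\theta:=\theta_02^{-r/3}$. Let $G_k(K)$ be the sum of
the exponential in \eqref{ExpS} and of those in \eqref{ExpT} with $a=0$ and
$a=\lambda/3$. Set
\[
Z_k:=\int G_k\,d\mu,\qquad R(\delta):=\sum_{k\ge0:\ 2^{-k-1}<\delta}2^{-k}\log^+Z_k .
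\]
By Fubini's theorem $\bE Z_k\le C$, so $\bE R(\delta)\le C\delta$.

Fix $\omega$ such that all the $Z_k$ are finite, and a partition $\pi$ with
$H^r_\mu(\pi)<\infty$. From now on $k$ ranges over the integers $k\ge0$ with
$2^{-k-1}<|\pi|$. For each $k$ there is $K_k\in U^r_k(\pi)$ with
$G_k(K_k)\le Z_k/\mu(U^r_k(\pi))$. Write $N_k:=N_k(K_k)$ and
$\Lambda_k:=\log^+Z_k-\log\mu(U^r_k(\pi))$. Then
\begin{equation}\label{AtKk}
2^k|S_k(K_k)|\le C_1\theta N_k+\frac{\Lambda_k}{\theta},\qquad
T^a_k(K_k)\le C\big(e^{-c_0a/2}N_k+\Lambda_k\big)
\end{equation}
for $a\in\{0,\lambda/3\}$. Moreover
\begin{equation}\label{Sums}
\sum_k2^{-k}\Lambda_k=H^r_\mu(\pi)+R(|\pi|),\qquad\sum_k2^{-k}N_k\le56 .
\end{equation}
For the last bound, notice that the gaps in $\cG_k(K_k)$ have distinct partners
$I\in\cG(\pi)$, with $2^{-k-3}\le|I|\le2^{-k+3}$. A given $I$ satisfies these
inequalities for at most seven values of $k$.

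\emph{Step 3.} It remains to pass from $K_k$ to $\pi$. Every gap of $\pi$ with
$\chi_k(|I|)>0$ is the partner of a gap in $\cG_k(K_k)$. Let $J\in\cG_k(K_k)$ and let
$I$ be its partner. Then $I\subseteq J^*$, $|J^*|\le5\cdot2^{-k}$ and $|J^*|\le3|I|$.
Use \eqref{Chen} to compare $\bX_I$ and $\bX_J$ with $\bX_{I\cap J}$. Every term of the
differences involves an interval of length at most $2^{-k-r}$, and so
$|\bX_I-\bX_J|\le C2^{-r/3}2^{-k}\zeta(J^*)$. We also have
$|\chi_k(|I|)-\chi_k(|J|)|\le6\cdot2^{-r}$ and $|\bX_J|\le5\cdot2^{-k}\zeta(J^*)$.
Summing over $J$,
\[
|S_k(\pi)-S_k(K_k)|\le C2^{-r/3}2^{-k}T^0_k(K_k).
\]
Since $E^\pi_1=\sum_kS_k(\pi)$, the bounds \eqref{AtKk} and \eqref{Sums} give
\eqref{Key1}.

Finally, each gap $I$ of $\pi$ has $\chi_k(|I|)>0$ for some $k$, and then
$v_I\le|J^*|\zeta(J^*)$ for its partner $J$. If $v_I>\lambda|I|$, it follows that
$\zeta(J^*)>\lambda/3$. The left side of \eqref{Key2} is therefore at most
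$5\sum_k2^{-k}T_k^{\lambda/3}(K_k)$, and we conclude by \eqref{AtKk} and \eqref{Sums}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Suff}]
\emph{Step 1.} Suppose that $X$ is a local martingale. Stop it when the Lipschitz
constant of $\operatorname{tr}[X]$ first exceeds an integer $m$, and divide by $\sqrt m$.
This reduces us to the setting of Lemma \ref{ExpMom}. Apply Proposition \ref{Key} to $X$
stopped at each rational $q\in[0,1]$, with all integers $r\ge5$ and $\lambda\ge0$. Each
of the countably many functions $R$ tends to $0$ at $0$ a.s. Outside a single null set,
\eqref{HrH} then shows that $H_\mu(\pi_n)\to0$ implies $E^{\pi_n}_q\to0$ for all rational
$q$, and
\begin{equation}\label{UI}
\lim_{\lambda\to\infty}\limsup_{n\to\infty}
\sum_{I\in\cG(\pi_n)}v_I\1_{\{v_I>\lambda|I|\}}=0 .
\end{equation}
For $s<t$, the increment $|E^{\pi}_t-E^{\pi}_s|$ is at most twice the sum of $v_I$ over
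the gaps which meet $[s,t]$. It is thus at most
\[
2\lambda(t-s+2|\pi|)+2\sum_{I\in\cG(\pi)}v_I\1_{\{v_I>\lambda|I|\}} .
\]
By \eqref{UI}, $E^{\pi_n}\to0$ uniformly.

In general let $X=X_0+M+V$ be the canonical decomposition. Integrating by parts, we see
that $\bX_{s,t}$ differs from the same quantity for $M$ by
\[
\int_s^t\big(X_{s,u}\otimes dV_u+dV_u\otimes M_{u,t}\big).
\]
By uniform continuity, these terms contribute a uniformly vanishing amount to
$E^{\pi_n}$. This proves item \ref{sRS}.

\emph{Step 2.} Let $d=1$. We must show that $(L_1^{\pi_n})_n$ is equi-integrable. Let
$o_I$ be the oscillation of $X$ on $I$. The squared oscillations of $V$ have vanishing
sum, so \eqref{UI} for $M$ gives
\begin{equation}\label{UI2}
\lim_{\lambda\to\infty}\limsup_{n\to\infty}
\sum_{I\in\cG(\pi_n)}o_I^2\1_{\{o_I^2>\lambda|I|\}}=0 .
\end{equation}
On each $I\in\cG(\pi_n)$ define $g_n:=X_I^2/|I|$ and $b_n:=[X]_I/|I|$, and let
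$b:=d[X]/dt$. By \eqref{UI2} the functions $g_n$ are equi-integrable on $[0,1]$, and so by
item \ref{sRS} they converge weakly in $L^1$ to $b$. Also $b_n\to b$ a.e., by Lebesgue's
differentiation theorem. Hence
\begin{equation}\label{Flat}
\limsup_n\int_0^1g_n\1_{\{b_n<1/\lambda\}}\,dt
\le\int_0^1b\,\1_{\{b\le2/\lambda\}}\,dt\le\frac2\lambda .
\end{equation}

Call a gap \emph{regular} if $o_I^2\le\lambda|I|$ and $[X]_I\ge|I|/\lambda$. By
\eqref{UI2} and \eqref{Flat}, the other gaps contribute to $L^{\pi_n}_1$ a function
whose $L^1$ norm has arbitrarily small upper limit when $\lambda$ is large.

Let $\ell_I$ be the term of $L_1^{\pi_n}$ which comes from a regular gap. Let $h\ge0$ be
in $L^2(du)$, with centred Hardy--Littlewood maximal function $h^*$. For each $t\in I$
we have $\ell_I\le2o_I\1_{[X_t-o_I,X_t+o_I]}$, and so
$\int h\ell_I\le4o_I^2h^*(X_t)$. Since $o_I^2\le\lambda^2[X]_I$, we may average over $t$
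with respect to $d[X]$ and obtain
\[
\sum_{I\text{ regular}}\int h\ell_I\,du
\le4\lambda^2\int_0^1h^*(X_t)\,d[X]_t
=4\lambda^2\int h^*\ell\,du\le C\lambda^2\|h\|_2\|\ell\|_2 .
\]
Here $\ell$ is the semimartingale local time at time $1$, which is a.s.\ bounded with
compact support. For fixed $\lambda$, the regular part of $L_1^{\pi_n}$ is thus bounded
in $L^2$. As all these functions vanish outside the range of $X$, equi-integrability
follows. The pathwise and the semimartingale local time are densities of the same
occupation measure, so they agree a.e.
\end{proof}

We deduce the almost sure Wong--Zakai theorem along any sequence of vanishing entropy.
For the terminology, and for the case of refining partitions, see \cite{FV10}.

\begin{corollary}\label{WZ}
Let $X$ be a Brownian motion in $\bR^d$ with $d\ge2$, let $p\in(2,3)$, and let
$(\pi_n)_n$ be deterministic with vanishing mesh. The canonical lifts of the polygonal
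interpolations of $X$ along $\pi_n$ converge a.s.\ in $p$-variation to the Stratonovich
rough path if and only if $H_\mu(\pi_n)\to0$ for some $\mu$.
\end{corollary}
\begin{proof}
Necessity follows from item \ref{iArea} of Theorem \ref{Main}. Conversely, Theorem
\ref{Suff} gives uniform convergence of the lifts. Fix $p'\in(2,p)$. The polygons are
uniformly $1/p'$-H\"older. Between two partition points, the area of the polygon is the
area of $X$ minus the sum of the areas of $X$ over the intervening gaps. Hence the area
of the polygon over any $[s,t]$ is at most
\[
C(\omega)\,|t-s|^{2/p'}+\sum_{I\in\cG(\pi_n),\,I\subseteq[s,t]}v_I .
\]
The last sum is superadditive in $[s,t]$, and is bounded in $n$ by \eqref{UI}. So the
lifts are bounded in $p'$-variation, and interpolation \cite[Chapter 8]{FV10} gives
convergence in $p$-variation.
\end{proof}

Along a subsequence, Brownian paths belong to $\cL_p$ for all finite $p$
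\cite[Theorem 6.1]{DOS}. This need not hold for the whole sequence.

\begin{example}\label{NoLp}
There is a deterministic $\Pi$ such that a.e.\ Brownian path belongs to $\cL_1^\Pi$ but
to no $\cL_p^\Pi$ with $p>1$.
\end{example}
Let $S_m$ be the maximum of $\qv{W}^\pi_1$ over $\pi\subseteq2^{-m}\bZ$. The supremum
over all partitions is a.s.\ infinite \cite{Tay72}, so $s_m:=\bE S_m\to\infty$. Since
$\sqrt{S_m}$ is a supremum of centred Gaussian variables of variance at most one, its
variance is at most one. Hence $S_m/s_m\to1$ in probability.

For $j\ge1$ choose $m=m(j)\ge j$ such that $\delta_j:=1/(j^2s_m)\le2^{-j}$. Let $F_j$
consist of the partitions which on $[0,\delta_j]$ are subsets of $\delta_j2^{-m}\bZ$,
and which on $[\delta_j,1]$ coincide with a fixed partition of mesh at most $2^{-j}$.
Let $\Pi$ list $F_1,F_2,\dots$ in this order. By scaling,
$\bE\max_{F_j}\qv{W}^\pi_{\delta_j}=j^{-2}$, and the sum over $[\delta_j,1]$ has
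variance at most $2^{1-j}$. So item \ref{iQV} of Theorem \ref{Main} holds, and with it
item \ref{iLT}.

With probability tending to one, $|W|\le2^{-j/4}$ on $[0,\delta_j]$ and some
$\pi\in F_j$ has $\qv{W}^\pi_{\delta_j}\ge1/(2j^2)$. Then $L_1^\pi$ has mass at least
$1/(2j^2)$ on an interval of length $2^{1-j/4}$. This happens for infinitely many $j$
a.s., so $(L_1^{\pi_n})_n$ is unbounded in $L^p$ for every $p>1$.

\section{Necessity of the entropy condition}\label{sec-nec}

We use the following form of Talagrand's theorem; see \cite{Ta94} and
\cite[Section 10.2]{Ta14}. Let $Y_1,\dots,Y_N$ be independent with density
$\frac12e^{-|y|}$, and let $T\subseteq\bR^N$ be finite. There are partitions
$(\cA_m)_{m\ge0}$ of the set $T$, with $\#\cA_0=1$ and $\#\cA_m\le2^{2^m}$, such that
\begin{equation}\label{Tal}
\max_{t\in T}\sum_{m\ge0}2^m\Delta_m(t)\le C\,\bE\max_{t\in T}\sum_it_iY_i .
\end{equation}
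Here $\Delta_m(t)$ is the $\ell^\infty$ diameter of the element of $\cA_m$ which
contains $t$.

A \emph{cell} is an interval $Q^k_j=[j2^{-k},(j+1)2^{-k}]$ with $k\ge0$ and $j\in\bZ$.
Let
\[
f^k_j:=2^{k/2}\big(\1_{Q^k_j}-\1_{Q^k_{j+1}}\big).
\]
Suppose that each partition $\pi$ has been assigned a kernel $\kappa_\pi\in L^2(\bR^2)$
vanishing outside $[0,1]^2$. For an integer $R\ge1$ define the pseudo-distance
\[
\rho_R(\pi,\pi'):=\sup\big\{|\langle\kappa_\pi-\kappa_{\pi'},f^k_j\otimes f^k_{j'}\rangle|:
\ k\ge0,\ |j-j'|\le R\big\}.
\]
Let $f$ and $g$ each be a difference of the indicators of two cells of length $h$, and
suppose that all these cells lie in an interval of length $Rh$. Up to sign, $f$ and $g$
are telescoping sums of fewer than $R$ of the functions $h^{1/2}f^k_j$. Therefore
\begin{equation}\label{Tele}
|\langle\kappa_\pi-\kappa_{\pi'},f\otimes g\rangle|\le R^2h\,\rho_R(\pi,\pi').
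\end{equation}

\begin{lemma}\label{Proj}
Let $W,W'$ be independent Brownian motions and let $F$ be a finite family of partitions.
There is a probability $\mu$ on $F$ such that, for all $\pi\in F$,
\[
\int_0^\infty\log\frac1{\mu\{\pi':\rho_R(\pi,\pi')\le\e\}}\,d\e
\le C_R\,\bE\max_{\pi'\in F}\Big|\iint\kappa_{\pi'}(s,t)\,dW_s\,dW'_t\Big| .
\]
\end{lemma}
\begin{proof}
We first bound the Gram matrix of the $f^k_j$. If $k'<k$, then
$\langle f^k_j,f^{k'}_{j'}\rangle$ vanishes unless the centre of the support of $f^k_j$
is one of the three jump points of $f^{k'}_{j'}$. In that case it is at most
$2\cdot2^{-(k-k')/2}$ in absolute value. Each function thus has nonzero inner product
with at most three functions of any given order, its own order included. So the absolute
row sums of the Gram matrix are bounded, and the matrix is a bounded operator on
$\ell^2$.

For $\alpha=(k,j,j')$ with $|j-j'|\le R$ write $f_\alpha:=f^k_j$, $g_\alpha:=f^k_{j'}$
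and $t_\alpha(\pi):=\langle\kappa_\pi,f_\alpha\otimes g_\alpha\rangle$. Choose a finite
set $A$ of such triples for which, on $F\times F$,
\[
\rho_R(\pi,\pi')\le2\max_{\alpha\in A}|t_\alpha(\pi)-t_\alpha(\pi')| .
\]
Each $f^k_j$ occurs at most $2R+1$ times among the $f_\alpha$, and among the $g_\alpha$.
Hence the maps $\Phi,\Psi:\bR^A\to L^2(\bR)$ with $\Phi e_\alpha=f_\alpha$ and
$\Psi e_\alpha=g_\alpha$ have squared norm at most a constant $K=K_R$.

Let $\eta$ be a standard Gaussian vector in $\bR^A$ and $\xi$ an independent white noise.
Then
\[
\varphi\mapsto K^{-1/2}\Big(\langle\eta,\Phi^*\varphi\rangle
+\xi\big((K-\Phi\Phi^*)^{1/2}\varphi\big)\Big)
\]
is a white noise, and we may take it to be $dW$. Construct $dW'$ independently in the
same way, from $\Psi$ and a vector $\eta'$. By linearity and $L^2$ continuity in the
kernel,
\[
\bE\Big[\iint\kappa_\pi\,dW\,dW'\,\Big|\,\eta,\eta'\Big]
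=\frac1K\sum_{\alpha,\beta\in A}\langle\kappa_\pi,f_\alpha\otimes g_\beta\rangle\,
\eta_\alpha\eta'_\beta .
\]
Multiplying the pairs $(\eta_\alpha,\eta'_\alpha)$ by independent random signs preserves
their law, and averaging over the signs removes the terms with $\alpha\ne\beta$. Two
applications of Jensen's inequality therefore give
\[
\bE\max_{\pi\in F}\Big|\sum_{\alpha\in A}t_\alpha(\pi)\eta_\alpha\eta_\alpha'\Big|
\le K\,\bE\max_{\pi\in F}\Big|\iint\kappa_\pi\,dW\,dW'\Big| .
\]
The product $\eta_\alpha\eta'_\alpha$ has characteristic function $(1+u^2)^{-1/2}$, so
the sum of two independent copies has density $\frac12e^{-|y|}$. Thus the right side of
\eqref{Tal}, for $T=\{t(\pi):\pi\in F\}$, is at most $C_R$ times the expectation in the
statement.

For each $m$ and each element of $\cA_m$, choose one $\pi\in F$ whose image lies in it,
and give it mass $2^{-m-1}/\#\cA_m$. Let $\mu$ be the sum of these masses. Fix $\pi$ and
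write $\Delta_m=\Delta_m(t(\pi))$. The integrand in the statement vanishes for
$\e\ge2\Delta_0$, and is at most $2^{m+1}$ for $\e\ge2\Delta_m$. Since $\Delta_m\to0$, the
integral is at most $\sum_{m\ge1}2^{m+1}\cdot2\Delta_{m-1}$, and \eqref{Tal} concludes
the proof.
\end{proof}

The next lemma explains the appearance of the Hausdorff distance.

\begin{lemma}\label{Haus}
For the kernels $\kappa_\pi:=\sum_{I\in\cG(\pi)}\1_{I\times I}$ we have
$\rho_{20}\ge d_H/1600$.
\end{lemma}
\begin{proof}
Notice that
$\langle\kappa_\pi,f\otimes g\rangle=\sum_{I\in\cG(\pi)}(\int_If)(\int_Ig)$. Let
$\Delta:=d_H(\pi,\pi')>0$. Exchanging $\pi$ and $\pi'$ if necessary, we find $x\in\pi$
at distance $\Delta$ from $\pi'$. Let $(a,b)$ be the gap of $\pi'$ which contains $x$.
By symmetry we may assume that $x-a=\Delta\le b-x$. Take $h=2^{-k}$ in
$(\Delta/4,\Delta/2]$, so that every closed interval of length $\Delta$ contains a cell
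of length $h$. Choose such cells $P\subseteq[a,x]$ and $Q\subseteq[x,x+\Delta]$.

Suppose that $b-x\ge2\Delta$. The points of $(x,x+\Delta)$ are at distance greater than
$\Delta$ from $\pi'$, so none of them belongs to $\pi$. Take $f=g=\1_P-\1_Q$. Then
$\langle\kappa_{\pi'},f\otimes g\rangle=0$. On the other hand
$\langle\kappa_\pi,f\otimes g\rangle\ge h^2$, because the gap of $\pi$ which starts at
$x$ contains $Q$ and misses $P$, up to endpoints.

Suppose that $b-x<2\Delta$. Choose cells $P'\subseteq[a-\Delta,a]$ and
$Q'\subseteq[b,b+\Delta]$ of length $h$, and take $f=\1_P-\1_{P'}$ and
$g=\1_Q-\1_{Q'}$. Only a gap containing $x$ can meet the supports of both $f$ and $g$ in
sets of positive measure. Hence $\langle\kappa_\pi,f\otimes g\rangle=0$ and
$\langle\kappa_{\pi'},f\otimes g\rangle=h^2$.

In both cases the cells lie in an interval of length $5\Delta<20h$, and \eqref{Tele}
gives $\rho_{20}(\pi,\pi')\ge h/400$.
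\end{proof}

\begin{proof}[Proof of Theorem \ref{TwoSided}]
Let $D:=\bE\sup_F|\qv{W}^\pi_1-1|$. We start with the upper bound. Suppose that
$\sup_FH_\mu\le h<\infty$, so that $|\pi|\le h$ on $F$. Since
$\qv{W}^\pi_1-1=2E^\pi_1$, the bounds \eqref{Key1} and \eqref{HrH} give
$D\le C2^{-r/3}+C2^{4r/3}h$ for all $r\ge5$. Choose $2^{5r/3}$ of the order of
$\max(1,1/h)$, and let $h\downarrow\gamma(F)$.

For the lower bound we may assume that $D<\infty$. If $I$ is a gap of $\pi\in F$, then
$\bE[\qv{W}^\pi_1-1\mid W_I]=W_I^2-|I|$. Hence $|\pi|\le CD$ on $F$.

Next, $W^\pm:=(W\pm W')/\sqrt2$ are Brownian motions, and for the kernels of Lemma
\ref{Haus}
\[
\iint\kappa_\pi\,dW\,dW'=\sum_{I\in\cG(\pi)}W_IW'_I
=\tfrac12\big(\qv{W^+}^\pi_1-\qv{W^-}^\pi_1\big).
\]
The supremum over $F$ of the absolute value of this expression has mean at most $D$. By
Lemmas \ref{Proj} and \ref{Haus} there is a universal $C$ such that the sets
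\[
\mathcal M_\pi:=\Big\{\mu:\ \int_0^1\log\frac1{\mu(B(\pi,\e))}\,d\e\le CD\Big\},
\qquad\pi\in F,
\]
have the finite intersection property. As the balls are closed, the portmanteau theorem
and Fatou's lemma show that each $\mathcal M_\pi$ is weakly closed. The probabilities on
$\cK$ form a compact space, so some $\mu$ belongs to every $\mathcal M_\pi$. For this
$\mu$ we have $H_\mu(\pi)\le|\pi|+CD\le C'D$ on $F$.
\end{proof}

L\'evy's area minus the polygonal area along $\pi$ equals
$\frac12\iint\kappa_\pi\,dW\,dW'$, where now
\begin{equation}\label{AreaK}
\kappa_\pi(s,t):=\operatorname{sgn}(t-s)\sum_{I\in\cG(\pi)}\1_{I\times I}(s,t).
\end{equation}
For these kernels we compare partitions one scale at a time.

\begin{lemma}\label{AreaSep}
Let $r\ge5$ and $R=2^{r+4}$. If $\pi$ and $\pi'$ are not $(k,r)$-close, then
$\rho_R(\pi,\pi')\ge2^{-k-3r-9}$ for the kernels \eqref{AreaK}.
\end{lemma}
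\begin{proof}
Let $\delta:=2^{-k-r}$ and $h:=\delta/2$. All cells below have length $h$. We may assume
that a gap $(a,b)\in\cG_k(\pi')$ has no partner in $\pi$. Choose cells
$P'\subseteq[a-\delta,a]$ and $Q'\subseteq[b,b+\delta]$.

Suppose that $\pi$ meets $[a+\delta,b-\delta]$. Choose cells $P\subseteq[a,a+\delta]$ and
$Q\subseteq[b-\delta,b]$, and take $f=\1_P-\1_{P'}$ and $g=\1_Q-\1_{Q'}$. As in Lemma
\ref{Haus}, $\langle\kappa_\pi,f\otimes g\rangle=0$ and
$\langle\kappa_{\pi'},f\otimes g\rangle=h^2$.

Otherwise a gap $(s,t)$ of $\pi$ contains $[a+\delta,b-\delta]$. It is not a partner of
$(a,b)$, so $s<a-\delta$ or $t>b+\delta$. By symmetry we may assume the latter. Choose a
cell $P\subseteq[a+\delta,b-\delta]$, and take $f=\1_{P'}-\1_P$ and $g=\1_P-\1_{Q'}$. For
any antisymmetric kernel $\kappa$,
\[
\langle\kappa,f\otimes g\rangle
=\iint_{P'\times P}\kappa-\iint_{P'\times Q'}\kappa+\iint_{P\times Q'}\kappa .
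\]
For $\kappa_{\pi'}$ all three terms vanish. For $\kappa_\pi$ the first two cancel and
the third is $h^2$, because $P$ and $Q'$ lie in the same gap of $\pi$.

In both cases the cells lie in $[a-\delta,b+\delta]$, whose length is at most $Rh$. Now
\eqref{Tele} gives $\rho_R(\pi,\pi')\ge h/R^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
By Theorem \ref{Suff}, item \ref{iEnt} implies items \ref{iSem}, \ref{iLT} and
\ref{iArea}. Each of items \ref{iSem} and \ref{iLT} implies item \ref{iQV}. Put
$F_N:=\{\pi_n:n\ge N\}$.

Assume item \ref{iQV}. The limit is $1$, since it is so in $L^2$. Scholium \ref{Chaos}
gives $\bE\sup_{F_N}|\qv{W}^\pi_1-1|\to0$, and so $\gamma(F_N)\to0$ by Theorem
\ref{TwoSided}. For each $j\ge1$ choose $N_j$ and $\mu_j$ with $H_{\mu_j}\le j^{-2}$ on
$F_{N_j}$, and let $\mu:=\sum_j2^{-j}\mu_j$. By \eqref{Mix},
$H_\mu\le(1+j)j^{-2}$ on $F_{N_j}$. This proves item \ref{iEnt}.

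Assume item \ref{iArea}. The limit is L\'evy's area, since it is so in $L^2$. For the
kernels \eqref{AreaK}, Scholium \ref{Chaos} then gives
\[
a_N:=\bE\sup_{\pi\in F_N}\Big|\iint\kappa_\pi\,dW\,dW'\Big|\to0 .
\]
Fix $r\ge5$ and a finite $F\subseteq F_N$, and let $\mu$ be given by Lemma \ref{Proj}
with $R=2^{r+4}$. By Lemma \ref{AreaSep}, $U^r_k(\pi)$ contains the $\rho_R$-ball of
radius $2^{-k-3r-10}$ around $\pi$. Comparing a sum with an integral, we get
$H^r_\mu\le C_ra_N$ on $F$. Now \eqref{Key1} gives
\[
\bE\max_{\pi\in F}\big|\qv{W}^\pi_1-1\big|
\le C2^{-r/3}+C_r\Big(a_N+\sup_{n\ge N}|\pi_n|\Big).
\]
Let $F$ increase to $F_N$, then let $N\to\infty$, and finally $r\to\infty$. We obtain
$\bE\sup_{F_N}|\qv{W}^\pi_1-1|\to0$, which implies item \ref{iQV}.
\end{proof}

\section{Dependence on random partitions}\label{sec-dep}

By \cite[Theorem 7.4]{DOS}, partitions which are allowed to look into the future of $W$
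can produce any quadratic variation. We now determine which \emph{laws} of partitions
leave room for a distortion. The answer involves no auxiliary measure, since each law
serves as its own.

\begin{theorem}\label{Random}
Let $(\nu_n)_n$ be probabilities on the set of partitions. The following are equivalent.
\begin{enumerate}
\item\label{rAll} Whenever random partitions $\pi_n$ with laws $\nu_n$ are defined on the
same space as a Brownian motion $W$, we have $\qv{W}^{\pi_n}_1\to1$ in probability.
\item\label{rEnt} $\nu_n\{\pi:H_{\nu_n}(\pi)>\eta\}\to0$ for every $\eta>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume item \ref{rEnt}. Apply Proposition \ref{Key} with $\mu=\nu_n$ to $W$ in its own
filtration, and call $R_n$ the resulting function. The bound \eqref{Key1} holds for all
partitions at once, and therefore also for $\pi_n$. Both $H_{\nu_n}(\pi_n)$ and $|\pi_n|$
tend to $0$ in probability. So does $R_n(|\pi_n|)$, because
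\[
\bP\big(R_n(|\pi_n|)>\eta\big)\le\bP(|\pi_n|>\delta)+C\delta/\eta .
\]
Item \ref{rAll} follows from \eqref{HrH}, since $r$ is arbitrary.

Assume item \ref{rAll} and fix $\eta>0$. Let $\Gamma$ be the Borel set of pairs
$(w,\pi)$ with $|\qv{w}^\pi_1-1|>\eta$. Let $\beta_n$ be the supremum of the probability
of $\Gamma$ over all couplings of Wiener measure and $\nu_n$. Any sequence of couplings
can be realised with a single $W$, so $\beta_n\to0$. By Kellerer's duality theorem
\cite{Ke84}, $\beta_n$ is the infimum of $\bP(W\in A)+\nu_n(B)$ over Borel sets $A,B$
such that each $(w,\pi)\in\Gamma$ has $w\in A$ or $\pi\in B$. Taking complements of
nearly optimal sets $B$, we find Borel families $F_n$ with
\[
\nu_n(F_n)\to1,\qquad\bP\Big(\sup_{\pi\in F_n}|\qv{W}^\pi_1-1|>\eta\Big)\to0 .
\]
For large $n$, Scholium \ref{Chaos} and Theorem \ref{TwoSided} give a probability $\mu_n$
with $H_{\mu_n}\le C\eta$ on $F_n$. In particular $|\pi|\le C\eta$ on $F_n$.

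It remains to replace $\mu_n$ by $\nu_n$. Let
$\phi_\e(\pi):=\mu_n(B(\pi,\e/2))/\nu_n(B(\pi,\e))$, which is well defined
$\nu_n$-a.e. If $d_H(\pi,K)\le\e/2$, then $B(\pi,\e)\supseteq B(K,\e/2)$. Fubini's
theorem therefore gives $\int\phi_\e\,d\nu_n\le1$. Since $\log\phi_\e\le\phi_\e$,
\[
H_{\nu_n}(\pi)\le2H_{\mu_n}(\pi)+\int_0^{C\eta}\phi_\e(\pi)\,d\e
\qquad\text{for $\nu_n$-a.e. }\pi\in F_n .
\]
Thus $\int_{F_n}H_{\nu_n}\,d\nu_n\le3C\eta$ for large $n$. As $\nu_n(F_n)\to1$ and $\eta$
is arbitrary, item \ref{rEnt} follows.
\end{proof}

\appendix
\section{Proof of Lemma \ref{ExpMom}}

Conditioning on an event in $\cF_a$ preserves the hypotheses after time $a$. By scaling,
it is therefore enough to take $J=[0,1]$ and to prove that $\|\zeta(J)\|_p\le Cp$ for all
$p\ge6$.

Every continuous local martingale $N$ with $N_0=0$ satisfies
$\|N_t\|_p\le C\sqrt p\,\|[N]_t^{1/2}\|_p$ for $p\ge2$; see \cite{CK91}. We apply this
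twice, using Minkowski's inequality the second time, and get
\[
\|X_{s,t}\|_p\le C\sqrt{p(t-s)},\qquad\|\bX_{s,t}\|_p\le Cp(t-s).
\]
Let $K_m$ be the maximum of $|X_D|^2+|\bX_D|$ over the $2^m$ dyadic intervals $D$ of order
$m$. Then $\|K_m\|_p\le Cp\,2^{m/p-m}$. Hence $\Xi:=\sum_m2^{2m/3}K_m$ satisfies
$\|\Xi\|_p\le Cp$ for $p\ge6$.

Let $s<t$ be dyadic rationals with $2^{-m-1}<t-s\le2^{-m}$. The interval $[s,t]$ is a
finite union of non-overlapping dyadic intervals of orders at least $m$, with at most two
of each order. By \eqref{Chen},
\[
|X_{s,t}|^2+|\bX_{s,t}|\le C\Big(\sum_{m'\ge m}K_{m'}^{1/2}\Big)^2
\le C\,\Xi\,(t-s)^{2/3}.
\]
By continuity $\zeta(J)\le C\,\Xi$, which completes the proof. \qed

\end{document}
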